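\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\sol}{L^2_{\mathrm{div}}}
\newcommand{\app}{\mathrm{app}}
\newcommand{\lin}{\mathrm{lin}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

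\numberwithin{equation}{section} \allowdisplaybreaks

\begin{document}

\title[Unstable spectrum forces nonlinear instability]{Unstable spectrum of the 3D Euler equation forces nonlinear instability in $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a linearization principle for smooth steady Euler flows on $\T^3$ that requires neither an eigenvalue nor a spectral gap. The linearized evolution grows exponentially in the energy space if and only if perturbations of size $\delta$ in an arbitrarily strong norm can reach a fixed size in $C^1$, modulo translations, in time $O(|\log\delta|)$. If the flow has a degenerate stagnation point of one particular kind, the fixed size is replaced by $|\log\delta|^{-3}$. The theorem covers the shortwave instabilities that make up the continuous spectrum, and it is false in two dimensions.

{\bf Le spectre instable de l'\'equation d'Euler 3D entra\^ine l'instabilit\'e non lin\'eaire dans $C^1$}.
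Pour un \'ecoulement stationnaire r\'egulier sur $\T^3$, l'\'evolution lin\'earis\'ee cro\^it exponentiellement dans $L^2$ si et seulement si des perturbations de taille $\delta$ dans une norme arbitrairement forte peuvent atteindre une taille fixe dans $C^1$, aux translations pr\`es, en temps $O(|\log\delta|)$. En pr\'esence de certains points d'arr\^et d\'eg\'en\'er\'es, cette taille est remplac\'ee par $|\log\delta|^{-3}$.
\end{abstract}

\keywords{Euler equation, essential spectrum, nonlinear instability, Lyapunov exponents, vortex stretching}
\subjclass[2020]{35Q31; 76E09; 76E30}

\maketitle

\section{Background}

One studies the spectrum of the linearized Euler equation in the hope that it detects instability of the fluid itself. Whether it does is an old question, see Yudovich \cite{Y}. In three dimensions most of the known linear instabilities belong to the continuous spectrum. This is the case for the elliptic instability of Pierrehumbert \cite{P} and Bayly \cite{Bayly}, and for the instability due to exponential stretching, anticipated by Arnold \cite{A} and established by Friedlander and Vishik \cite{FV} and Lifschitz and Hameiri \cite{LH}. Vishik \cite{V} expressed the radius of the continuous spectrum through a system of ODEs, and Shvydkoy \cite{S} proved that this spectrum is a solid annulus for all but countably many times.

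The general nonlinear theorems need spectral information of a different kind. Friedlander, Strauss and Vishik \cite{FSV} obtained instability from $H^s$ to $H^s$, $s>5/2$, under a spectral gap condition. Lin and Zeng \cite{LZ} constructed unstable manifolds when there is a gap that is wide compared with the Lyapunov exponents of the flow. They deduced instability in $L^2$ when the unstable subspace is finite dimensional. The planar results of \cite{G,BGS,VF,Lin} start from an unstable eigenvalue. By the annulus theorem there is no gap inside the continuous spectrum, so shortwave instability alone does not provide the hypotheses of these works. In the plane, transport is also known to produce growth of a strong norm out of perturbations small in that same norm, see Koch \cite{Koch} and Alazard and Said \cite{AS}. Recently Dai \cite{Dai} proved shortwave instability of certain compactly supported equilibria and announced a nonlinear analysis of that family.

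In this paper we show that in three dimensions exponential growth of the linearized group, whatever its origin, is equivalent to nonlinear instability on the logarithmic time scale. The perturbation is small in as strong a norm as one wishes, and the deviation is measured in the $C^1$ norm of the velocity. No condition is placed on the spectrum or on the Lyapunov exponents. For one class of degenerate stagnation points we lose a power of a logarithm in the size of the deviation. We do not obtain a deviation of order one in the energy norm; that question remains open.

\section{Technical description of the result}

Let $u_0\in C^\infty(\T^3)$, $\T^3=\R^3/2\pi\Z^3$, be a steady solution of
\begin{equation}\label{e:euler}
u_t+u\cdot\n u+\n p=0,\qquad \n\cdot u=0.
\end{equation}
We write $\f_t$ for its flow, $\omega_0$ for its vorticity, $\p u_0$ for its Jacobian matrix, and $\PP$ for the Leray projection. The operator $Lv=-\PP(u_0\cdot\n v+v\cdot\n u_0)$ generates a group $G_t$ on the space $\sol$ of divergence-free fields. Its growth bound is
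$$
\Gamma=\lim_{t\to\infty}t^{-1}\log\|G_t\|_{\sol\to\sol}.
$$
Thus $\Gamma>0$ exactly when $G_1$ has spectrum outside the closed unit disc.

Short waves are governed by the bicharacteristic-amplitude system
\begin{equation}\label{e:BAS}
x_t=u_0(x),\qquad \xi_t=-\p u_0^\top\xi,\qquad b_t=-\p u_0\,b+2(\p u_0\,b\cdot\xi)\,\xi|\xi|^{-2},
\end{equation}
which conserves $b\cdot\xi$. Let $B_t(x_0,\xi_0)$ be the solution operator of the last equation on the plane $\xi_0^\perp$, and put
$$
M=\lim_{t\to\infty}t^{-1}\log\max_{x,\xi}|B_t(x,\xi)|,\qquad
\nu_*=\lim_{t\to\infty}t^{-1}\log\max_x|\p\f_t(x)^{-1}|.
$$
Vishik's theorem \cite{V} states that the essential spectral radius of $G_1$ is $e^M$. In particular, the spectrum in $\{|z|>e^M\}$ consists of isolated eigenvalues of finite algebraic multiplicity. For two solutions $b,\tilde b\perp\xi$ the determinant $\det(b,\tilde b,\xi)$ is constant, so $|B_t|^2\geq|\xi_0|/|\xi(t)|$. The maximum of the right side over $\xi_0$ is $|\p\f_t|\geq|\p\f_t^{-1}|^{1/2}$. This recovers the known fact that stretching implies linear instability:
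\begin{equation}\label{e:chain}
\Gamma\geq M\geq\nu_*/4\geq0.
\end{equation}

A Galilean boost makes every non-constant flow on the torus drift away from itself. To exclude this trivial effect we use only perturbations of mean zero, and we measure the distance to the whole family of translates,
$$
d(u)=\min_{a\in\T^3}\|u-u_0(\cdot+a)\|_{C^1}.
$$
Call a stagnation point $x_*$ of $u_0$ \emph{exceptional} if $\p u_0(x_*)$ is symmetric of rank two, and $x_*$ does not lie on a smooth closed curve of stagnation points along which the eigenvalues of $\p u_0$ are constant.

\begin{theorem}\label{t:main}
Let $u_0$ be a smooth steady Euler flow on $\T^3$ without exceptional stagnation points. The following are equivalent.
\begin{itemize}
\item[(i)] $\Gamma>0$.
\item[(ii)] There are $\e_0,C_0>0$ with the following property. For every $\ell\in\mathbb N$ and every sufficiently small $\delta>0$ there exist a time $t_\delta\leq C_0|\log\delta|$ and a smooth solution $u$ of \eqref{e:euler} on $[0,t_\delta]$, with the same mean as $u_0$, such that
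\begin{equation}\label{e:main}
\|u(0)-u_0\|_{C^\ell}\leq\delta,\qquad d(u(t_\delta))\geq\e_0.
\end{equation}
\end{itemize}
For an arbitrary smooth steady flow the equivalence holds with $\e_0$ in \eqref{e:main} replaced by $|\log\delta|^{-3}$.
\end{theorem}

Since $\e_0$ does not depend on $\ell$, (ii) gives Lyapunov instability from $C^\infty$ to $C^1$. There are no exceptional points if all stagnation points are non-degenerate, or if $\omega_0$ has no zeros, or if $u_0$ is independent of one coordinate. By \eqref{e:chain}, each such flow satisfies (ii) as soon as it has a positive Lyapunov exponent. Examples are the ABC flows with non-degenerate stagnation points \cite{Dombre}, among them the $1{:}1{:}1$ flow, the chaotic non-vanishing ABC flows of \cite{EKP}, and all planar flows with a non-degenerate saddle, regarded as flows on $\T^3$. The theorem applies equally when $M>0$ without any stretching, as in \cite{Dai}.

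The main case is $\nu_*>0$. The difficulty is that unknown faster modes may grow and saturate at a small amplitude long before a chosen short wave becomes visible. One then cannot compare the solution with the linear one, so we argue geometrically.

Suppose the solution stays near $u_0$. Its high derivatives then grow at a rate determined by the orbit of strongest compression alone (Sections \ref{s:tame} and \ref{s:orbit}). Consider the set of particles that remain trapped near this orbit. The rate is just good enough to show that, along suitable curves, this set is smoother than the initial vorticity (Section \ref{s:trapped}). But the trapped set must consist of vortex lines, since otherwise the vorticity would be stretched. A small ripple in the initial vortex lines makes these two properties incompatible (Section \ref{s:end}). The case $\nu_*=0$ and the implication (ii)$\Rightarrow$(i) are treated in Section \ref{s:zero}.

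A smooth solution can be continued as long as $d(u)$ stays bounded \cite{BKM}. Hence, to prove \eqref{e:main}, it suffices to refute the assumption that the solution exists and satisfies $d(u)\leq\e_0$ on a time interval of logarithmic length.

\section{Growth of high derivatives near the equilibrium}\label{s:tame}

We first take care of translations. Let $\cT=\{a\cdot\n u_0:a\in\R^3\}$, a subspace of $\ker L$, and let $\cN\subset\R^3$ be the orthogonal complement of $\{a:a\cdot\n u_0=0\}$. The translates of $u_0$ form a compact embedded submanifold of $L^2$, parametrized near $u_0$ by small $a\in\cN$. So if $d=d(u_0+v)$ and $\|v\|_2$ are small, there is $a\in\cN$ with
\begin{equation}\label{e:orbit}
|a|\leq C(d+\|v\|_2),\qquad \|v-a\cdot\n u_0\|_{C^1}\leq d+C|a|^2.
\end{equation}
In particular $\|v\|_{C^1}\leq C(d+\|v\|_2)$.

Let $[X,Y]=X\cdot\n Y-Y\cdot\n X$, $Z=[\omega_0,\cdot\,]$ and $\cB=\curl(-\Delta)^{-1}$. Since $u_0$ is steady, $[u_0,\omega_0]=0$.

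\begin{lemma}\label{l:frame}
Let $\e$ be small, and let $u$ be a smooth solution on $[0,T]$ with the same mean as $u_0$, such that $\|u(0)-u_0\|_{C^1}\leq\e$ and $d(u(t))\leq\e$. There is a path $a(t)$, $a(0)=0$, such that the shifted vorticity $\omega=\omega_0+w=\curl u(t,\cdot+a(t))$ solves $\omega_t+[u_0+V,\omega]=0$, where $\|V\|_{C^1}\leq C\e$ and
\begin{equation}\label{e:w}
w_t+[u_0,w]=ZV-[V,w],\qquad V=\cB w+\bar V(t),\qquad |\bar V|\leq C\|w\|_2.
\end{equation}
Here $\bar V$ is constant in space, and $C$ depends only on $u_0$.
\end{lemma}

\begin{proof}
The field $v=u(t,\cdot+a(t))-u_0$ solves $v_t=\dot a\cdot\n(u_0+v)+Lv-\PP(v\cdot\n v)$. Require that $a\in\cN$ and $v_t\perp\cT$. Integration by parts shows that, while $\|v\|_2$ is small, this is a non-singular ODE for $a$, with $|\dot a|\leq C\|v\|_2$. The projection of $v$ onto $\cT$ is constant, hence $O(\e)$. Projecting \eqref{e:orbit} onto $\cT$ shows that the vector appearing there is $O(\e)$. Thus $\|v\|_{C^1}\leq C\e$, and by continuity the construction extends to $[0,T]$. Put $V=v-\dot a$.
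\end{proof}

The rate at which pure transport can increase $k$ derivatives of a vector field is
$$
\beta_k=\lim_{t\to\infty}t^{-1}\log\max_x|\p\f_t(x)|\,|\p\f_t(x)^{-1}|^k.
$$
The term $ZV$ in \eqref{e:w} has the same order as $w$, and a direct estimate adds its norm to this rate. We cannot afford that loss, and for large $k$ it does not occur. The proof differentiates along a vector field that commutes with the flow, as in Chemin's theory of striated regularity \cite{Ch}.

\begin{proposition}\label{p:tame}
For $2\leq q<\infty$ there is $K_q>0$, independent of $k$, with the following property. For every $k\geq1$ and $\beta>\max(\beta_k,K_q)$ there are $\e,C>0$ such that every smooth solution of \eqref{e:w} with $\|V\|_{C^1}\leq\e$ on $[0,T]$ satisfies
$$
\|w(t)\|_{W^{k,q}}\leq Ce^{\beta t}\|w(0)\|_{W^{k,q}},\qquad 0\leq t\leq T.
$$
The same bound holds for the vorticity of any mean zero solution of $v_t=Lv$.
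\end{proposition}

\begin{proof}
Let $D_t=\p_t+(u_0+V)\cdot\n$ and $Y_j=\n^{k-j}Z^jw$ for $0\leq j\leq k$. By the Jacobi identity, $Z$ commutes with $[u_0,\cdot\,]$. Since $Z$ has a scalar principal symbol, $Z\cB-\cB Z$ is a pseudodifferential operator of order $-1$. Hence $Z^j\cB-\cB Z^j$ has order $j-2$. Applying $\n^{k-j}Z^j$ to \eqref{e:w}, we get
\begin{align}
D_tY_j&=\mathcal A_jY_j+\n^{k-j}\cB Z^{j+1}w+R_j,\qquad j<k,\label{e:Yj}\\
D_tY_k&=\p u_0\,Y_k+Z\cB Y_k+R_k.\label{e:Yk}
\end{align}
Here $\mathcal A_j$ is the natural action of the matrix $\p u_0$ on tensors with one upper and $k-j$ lower indices, and
\begin{equation}\label{e:Rj}
\|R_j\|_q\leq C\|w\|_{W^{k-1,q}}+C\e\|w\|_{W^{k,q}}.
\end{equation}
Indeed, the linear terms in $R_j$ have order at most $k-1$ in $w$. The others are smooth multiples of $\n^iV\,\n^{i'}w$ with $i+i'\leq k+1$ and $i'\leq k$. The Gagliardo--Nirenberg inequalities bound these by $C\|V\|_{C^1}\|w\|_{W^{k,q}}+C\|w\|_\infty\|\n V\|_{W^{k,q}}$. The middle term in \eqref{e:Yj} has $L^q$ norm at most $C\|Y_{j+1}\|_q$.

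The operator $Z\cB$ has order zero. So the $L^q$ energy inequalities for \eqref{e:w} and \eqref{e:Yk} give a constant $K_q$, independent of $k$, such that for $\e\leq1$
\begin{equation}\label{e:crude}
\|w(t)\|_q\leq e^{K_qt}\|w(0)\|_q,\qquad \frac{d}{dt}\|Y_k\|_q\leq K_q\|Y_k\|_q+\|R_k\|_q.
\end{equation}

Fix $\beta'\in(\beta_k,\beta)$, and then $T_0$ with $\max_x|\p\f_{T_0}||\p\f_{T_0}^{-1}|^k\leq\frac12e^{\beta'T_0}$. Let $F(t,t')$ be the propagator of $\dot F=\p u_0F$ along a trajectory of $u_0+V$. For small $\e$, continuous dependence gives $|F||F^{-1}|^k\leq e^{\beta'T_0}$ whenever $t-t'=T_0$. By submultiplicativity, $|F||F^{-1}|^k\leq Ce^{\beta'(t-t')}$ for all $t\geq t'$. Since $|F^{-1}|\geq1$, this also bounds the propagator of each $\mathcal A_j$.

Write $\langle Y\rangle=\sup_te^{-\beta t}\|Y(t)\|_q$, and let $X=\sup_te^{-\beta t}\|w(t)\|_{W^{k,q}}$ and $X_0=\|w(0)\|_{W^{k,q}}$. Integrate \eqref{e:Yj} along trajectories, which preserve volume, and use \eqref{e:crude}. This gives
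$$
\langle Y_k\rangle\leq C(X_0+\langle R_k\rangle),\qquad \langle Y_j\rangle\leq C(X_0+\langle R_j\rangle+\langle Y_{j+1}\rangle).
$$
By \eqref{e:Rj}, interpolation and \eqref{e:crude}, we have $\langle R_j\rangle\leq(C\e+\theta)X+C_\theta X_0$ for every $\theta>0$. Descending from $j=k$ to $j=0$ yields $X\leq C_\theta X_0+C(\e+\theta)X$. The last term is absorbed when $\theta$ and $\e$ are small. For the linear equation, omit the quadratic terms.
\end{proof}

\section{Flows without exponential stretching}\label{s:zero}

We will use the fact that the growth bound is stable under a small additional transport. As in \cite{EM}, the loss of derivative disappears in Lagrangian coordinates.

\begin{lemma}\label{l:L2}
For $\Gamma'>\Gamma$ there are $\e,C>0$ with the following property. If $v,r,h$ are smooth and divergence-free, $\|v\|_{C^1}\leq\e$, and $r_t=Lr-\PP(v\cdot\n r)+h$, then
$$
\|r(t)\|_2\leq Ce^{\Gamma't}\|r(0)\|_2+C\int_0^te^{\Gamma'(t-t')}\|h(t')\|_2\,dt'.
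$$
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume $h=0$. With $u=u_0+v$ and $\QQ=I-\PP$ the equation reads $r_t+u\cdot\n r=\QQ(\p u\,r)-\PP(\p u_0\,r)$. Let $\Phi_t$ be the flow of $u$. Then $r\circ\Phi_t$ solves a linear ODE in $L^2$ with a bounded coefficient.

Composition with $\Phi_t$ turns $\QQ$ into the orthogonal projection onto the subspace $\{\p\Phi_t^{-\top}\n\psi:\psi\in H^1\}$. This projection depends continuously, in operator norm, on $\p\Phi_t\in L^\infty$. On a fixed interval $[0,T_0]$ we have $\Phi_t\to\f_t$ in $C^1$ as $\e\to0$, uniformly in $v$. So the coefficient converges in norm to the one for $v=0$, and $\|r(T_0)\|_2\leq(\|G_{T_0}\|+o(1))\|r(0)\|_2$. Choose $T_0$ with $\|G_{T_0}\|\leq\frac12e^{\Gamma'T_0}$ and iterate.
\end{proof}

For the rest of this section $\nu_*=0$. Then all $\beta_k$ vanish. Proposition \ref{p:tame}, together with the formula $G_ta=a-t\,a\cdot\n u_0$ for constant fields, gives a rate $K$ independent of $j$ such that
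\begin{equation}\label{e:Hj}
\|G_t\|_{H^j\to H^j}\leq C_je^{Kt},\qquad \|G_t\|_{H^1\to H^1}\leq C_\eta e^{(\Gamma+\eta)t}\quad\text{for all }\eta>0.
\end{equation}
The second bound follows from the first by interpolation with $L^2$.

\subsection{The case $\Gamma=0$}
By \eqref{e:chain}, if (i) fails then $\Gamma=0$ and $\nu_*=0$. Given $C_0$, put $\eta=1/(8C_0)$ and take $\ell>3+3K/\eta$. Let $v=u-u_0$ have mean zero, with $\|v(0)\|_{C^\ell}\leq\delta$. While $\|v\|_{C^1}$ is small, Lemma \ref{l:L2} with $r=v$ gives $\|v\|_2\leq C\delta e^{\eta t}$, and Proposition \ref{p:tame} gives $\|v\|_{H^\ell}\leq C\delta e^{Kt}$. Hence
$$
\|v\|_{C^1}\leq C\|v\|_{H^3}\leq C\delta e^{2\eta t}\leq C\delta^{3/4}\qquad\text{for }t\leq C_0|\log\delta|.
$$
By continuity this holds on the whole interval. So (ii) fails, in both of its forms.

\subsection{The case $\Gamma>M$}
This case is close to \cite{G,LZ}. Let $\Pi$ be the Riesz projection of $G_1$ for the eigenvalues of modulus $e^\Gamma$. Its range is finite dimensional and invariant under $G_t$. It therefore contains an eigenfunction, $Lf=zf$, with $\re z=\Gamma$. The field $f$ has mean zero, and we take it real if $z$ is real.

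By density there is a smooth $f_0$ with $\Pi f_0=f$. The fields $f_n=e^{-zn}G_nf_0$ converge to $f$ exponentially in $L^2$, and $\|f_n\|_{H^j}\leq C_je^{Kn}$ for every $j$. By interpolation they converge in every Sobolev space, so $f$ is smooth.

Put $A=\delta/\|f\|_{C^\ell}$, $v^{\lin}=A\re(e^{zt}f)$ and $u(0)=u_0+v^{\lin}(0)$. Let $\theta$ be a small constant, define $T$ by $Ae^{\Gamma T}=\theta$, and suppose $d(u)\leq\theta^2$ on $[0,T]$. With $v=u-u_0$, the difference $r=v-v^{\lin}$ solves the equation of Lemma \ref{l:L2} with $h=-\PP(v\cdot\n v^{\lin})$. While $\|r\|_2\leq Ae^{\Gamma t}$, we have $\|v\|_{C^1}\leq C\theta$ by \eqref{e:orbit}. The lemma with $\Gamma'=\frac32\Gamma$ then gives $\|r\|_2\leq C(Ae^{\Gamma t})^2$. By continuity this holds up to time $T$.

Now \eqref{e:orbit} implies $\dist_{L^2}(v^{\lin}(T),\cT)\leq C\theta^2$. But $L$ is invertible on the span of $\re f$ and $\im f$, and it vanishes on $\cT$. So this distance is at least $\theta/C$. This is a contradiction for a small $\theta$ independent of $\ell$.

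\subsection{The case $\Gamma=M>0$}
Fix $s>2\ell$, define $N$ by $\delta=N^{-s/2}$, and put $A=N^{-s}$ and $a(t)=Ae^{Mt}$. Let $T_1$ be the time at which $a=N^{-19/20}$, so that $T_1\leq2|\log\delta|/M$. We write $X\lesssim Y$ if $X\leq C_\eta N^\eta Y$ for every $\eta>0$, uniformly for $t\leq T_1$.

By submultiplicativity there are $x_0$ and real unit vectors $b_0\perp\xi_0$ such that $|B_{T_1}(x_0,\xi_0)b_0|\geq e^{MT_1}$. Let $\chi$ be a fixed cutoff supported in the unit ball, with $\chi(0)=1$. For $|x-x_0|<1$ put
$$
S(t,\f_tx)=\xi_0\cdot(x-x_0),\qquad \xi=\n S,\qquad b(t,\f_tx)=\chi(x-x_0)B_t(x,\xi_0)b_0.
$$
The matrices $\p\f_t^{\pm1}$ grow subexponentially. Since $b\cdot\xi$ is conserved, the propagator of the amplitude equation has growth rate $M$ on all of $\R^3$. Differentiating \eqref{e:BAS} and using Duhamel's formula, we find by induction on $j$ that
$$
|\xi|^{-1}+|\n^j\xi|\lesssim1,\qquad |\n^jb|\lesssim e^{Mt}.
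$$

Take the usual wave packet
$$
v^{\app}=-\frac AN\curl\Big(\frac{\xi\times b}{|\xi|^2}\sin NS\Big)=Ab\cos NS+\frac AN\,b'\sin NS.
$$
By \eqref{e:BAS}, $\p_tv^{\app}-Lv^{\app}=AN^{-1}\PP(b''\sin NS)$, where $b'$ and $b''$ obey the same bounds as $b$. Put $r_1=G_tv^{\app}(0)-v^{\app}$. Then \eqref{e:Hj} and the relation $b\cdot\xi=0$ give
\begin{equation}\label{e:r1}
\|r_1\|_2\lesssim a/N,\qquad \|\n r_1\|_2\lesssim a,\qquad \|v^{\app}\cdot\n v^{\app}\|_\infty\lesssim a^2.
\end{equation}
Let $\theta$ be a small constant, and let $T$ be the first time at which $AN\max|\xi||b|=\theta$. For large $N$ we have $T<T_1$, and $\|\n v^{\app}\|_\infty\leq2\theta$ on $[0,T]$.

Let $u(0)=u_0+v^{\app}(0)$. Then $v=u-u_0$ satisfies $\|v(0)\|_{C^\ell}\leq\delta$. Suppose $d(u)\leq\theta^2$ on $[0,T]$. The field $r=v-v^{\app}-r_1$ vanishes at $t=0$ and solves the equation of Lemma \ref{l:L2} with
$$
h=-\PP\big(r\cdot\n v^{\app}+v\cdot\n r_1+r_1\cdot\n v^{\app}+v^{\app}\cdot\n v^{\app}\big).
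$$
While $\|r\|_2\leq a$ we have $\|v\|_2\lesssim a$. Hence $\|v\|_{C^1}\leq C\theta^2$ by \eqref{e:orbit}, and $\|v\|_\infty\lesssim a^{2/5}$ by interpolation. By \eqref{e:r1}, the last three terms in $h$ are $\lesssim a^{7/5}$ in $L^2$. The first is at most $2\theta\|r\|_2$. For small $\theta$, Lemma \ref{l:L2} with $\Gamma'=\frac65M$ and Gronwall's inequality give $\|r\|_2\lesssim a^{7/5}$. By continuity this holds up to time $T$, so
\begin{equation}\label{e:close}
\|v(T)\|_{C^1}\leq C\theta^2,\qquad \|v(T)-v^{\app}(T)\|_2\lesssim N^{-133/100}.
\end{equation}

Let $x_1$ be a point where $AN|\xi||b|=\theta$ at time $T$, and let $\xi_1,b_1$ be the values there. Then $\|\n b(T)\|_\infty\lesssim N^{1/20}|b_1|$. Put $y=\pi\xi_1/(N|\xi_1|^2)$. On the ball of radius $N^{-1/10}$ about $x_1$,
$$
|y|^{-1}|v^{\app}(T,x+y)-v^{\app}(T,x)|=\frac{2\theta}{\pi}|\cos NS|+o(1).
$$
The root mean square of this over the ball tends to $\sqrt2\,\theta/\pi$. By \eqref{e:close}, replacing $v^{\app}$ with $v$ changes it by $\lesssim N^{1+3/20-133/100}=N^{-9/50}$. Thus $\|\n v(T)\|_\infty\geq\theta/3$. This contradicts \eqref{e:close} for a small $\theta$ independent of $\ell$.

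\section{Orbits of strongest compression}\label{s:orbit}

From now on $\nu_*>0$. We denote Lyapunov exponents by $\lambda_1\geq\lambda_2\geq\lambda_3$ and write $\lambda=\lambda_1$, $\nu=-\lambda_3$. Their sum is zero, so $\lambda-\nu=-\lambda_2$ and $\nu/2\leq\lambda\leq2\nu$.

\begin{lemma}\label{l:orbit}
The limit $\lambda_*=\lim_{k\to\infty}(\beta_k-k\nu_*)$ exists. There is $c>0$ such that $(\lambda_*,\nu_*)$ is attained, or approximated arbitrarily well, by the pairs $(\lambda,\nu)$ of invariant sets $\cK$ whose non-zero exponents are at least $2c$ in modulus and which are of one of the following kinds:
\begin{itemize}
\item[(a)] a hyperbolic stagnation point at which $\omega_0=0$;
\item[(b)] a closed streamline, or a smooth closed curve of stagnation points, with exponents $\nu,0,-\nu$ at every point;
\item[(c)] an exceptional stagnation point.
\end{itemize}
In case {\rm(b)}, $\omega_0$ is tangent to $\cK$.
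\end{lemma}

\begin{proof}
The uniform growth rate of a continuous subadditive function over a flow on a compact space is the supremum of its growth rates with respect to ergodic measures \cite{Sch}. Let $E$ be the closure of the set of pairs $(\lambda,\nu)$ of ergodic measures. Then $\beta_k=\max_E(\lambda+k\nu)$ and $\nu_*=\max_E\nu$. By compactness, $\beta_k-k\nu_*$ converges to $\lambda_*=\max\{\lambda:(\lambda,\nu_*)\in E\}$.

Suppose first that $(\lambda_*,\nu_*)$ belongs to a stagnation point $x_*$. There $\p u_0\,\omega_0=0$. If $\omega_0(x_*)=0$, then $\p u_0(x_*)$ is symmetric of rank at least two, and we are in one of the three cases.

If $\omega_0(x_*)\neq0$, the eigenvalues are $\nu_*,0,-\nu_*$. The flow of $\omega_0$ preserves $u_0$. So the closure of the vortex line through $x_*$ consists of stagnation points with the same eigenvalues. If it contains a zero of $\omega_0$, we use that point instead. Otherwise, let $x'$ be a forward limit point of the line. Since $\p u_0(x')$ has rank two, the stagnation points near $x'$ lie on one smooth arc, which must be the vortex line through $x'$. Our line therefore passes through $x'$ repeatedly. So it is closed, and (b) holds.

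If $(\lambda_*,\nu_*)$ belongs to no stagnation point, it is a limit of pairs of ergodic measures that give no mass to the stagnation set. Such a measure has exponents $\nu,0,-\nu$, the zero one in the direction of $u_0$. Hence $\lambda_*=\nu_*$. It suffices to find, for $0<\eta<\nu/6$, a closed streamline with top exponent at least $\nu-3\eta$. This is Katok's closing argument \cite{K}, see also \cite{WS,LLL}. We include it because $u_0$ may have zeros.

The Oseledets--Pesin reduction \cite[Supplement, \S2]{KH} provides, almost everywhere, measurable frames $Q(x)$ along the Oseledets directions and a measurable function $l\geq|Q^{\pm1}|$ with the following properties. In these frames $\p\f_1$ is diagonal, and the logarithms of the moduli of its entries are within $\eta$ of $\nu,0,-\nu$. Also $l\circ\f_{\pm1}\leq e^\eta l$. By Lusin's theorem and recurrence there is a point $x$ with $u_0(x)\neq0$ such that, with $x_j=\f_j(x)$,
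$$
x_n\to x,\qquad Q(x_n)\to Q(x),\qquad l(x_n)\leq2l(x)
$$
along a sequence $n\to\infty$.

Orbits of $\f_1$ of the form $x_j+Q(x_j)z_j$, $0\leq j\leq n$, solve $z_{j+1}=D_jz_j+h_j(z_j)$. Here $D_j$ is diagonal, $h_j(0)=0$, and $|\p h_j(z)|\leq Ce^{3\eta j_*}|z|$ with $j_*=\min(j,n-j)$. Prescribe the components $z_n^1=\alpha_1$, $z^2_{\lfloor n/2\rfloor}=0$ and $z_0^3=\alpha_3$, where $|\alpha_i|\leq\rho$. In the norm $\max_je^{4\eta j_*}|z_j|$ the inhomogeneous linear problem has a solution operator bounded uniformly in $n$. So for small $\rho$ a contraction gives a solution of norm $O(\rho)$, continuous in $\alpha$. Up to errors $O(\rho^2)+o(1)$, it satisfies $z_0=\alpha_3e_3$ and $z_n=\alpha_1e_1$.

For $|\tau|\leq\rho$ the closing condition $\f_\tau(x_n+Q(x_n)z_n)=x+Q(x)z_0$ takes the form
$$
Q(x)(\alpha_1e_1-\alpha_3e_3)+\tau u_0(x)=O(\rho^2)+o(1).
$$
The left side is an invertible linear function of $(\alpha_1,\alpha_3,\tau)$. By Brouwer's theorem there is a solution if $\rho$ is small and $n$ is large. Along the resulting closed streamline the derivatives in our frames are $D_j+O(\rho)$, followed by one factor $I+O(\rho)+o(1)$. Their product preserves a cone about $e_1$ and expands it by at least $\frac12e^{(\nu-2\eta)n}$. This gives the required exponent.

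Finally, in case (b) the vector $\omega_0$ is fixed by the monodromy, or lies in the kernel of $\p u_0$. Either way it is tangent to $\cK$.
\end{proof}

\section{Smoothness of the trapped set}\label{s:trapped}

\subsection{Constants, coordinates and initial data}
Let $K_0\geq c$ be a rate admissible in Proposition \ref{p:tame} for $q=k=2$. Put
$$
m=c/(4K_0),\qquad \kappa=mc/20.
$$
Fix $q\geq6$ with $3\nu_*/q\leq\kappa$. Then fix $k\geq10$, and after that a set $\cK$ from Lemma \ref{l:orbit}, so that
\begin{gather}
\max(\beta_j,K_q)<\lambda_*+j\nu_*+\kappa\quad\text{for }j=k-1,k,\label{e:choice1}\\
\lambda_*+(k-1)\nu_*\leq\lambda+(k-1)\nu+\kappa.\label{e:choice2}
\end{gather}
From here on $\lambda_i,\lambda,\nu$ refer to $\cK$, and $\Lambda=\diag(\lambda_1,\lambda_2,\lambda_3)$. Four small constants $\eta,\rho,\tau,\e$ will be fixed next, in this order. None of them depends on $\ell$.

Given $\ell$, choose an integer $s>\max(2\ell,k,2/m)$, define $N$ by $\delta=N^{-s/2}$, and put
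$$
A=N^{-s},\qquad D=AN^{1/2},\qquad T_*=\frac{2|\log A|}{c}=\frac{4|\log\delta|}{c}.
$$
All limits are taken as $N\to\infty$. Constants $C$ are independent of $N$. Those that multiply $\eta,\rho,\tau$ or $\e$ are also independent of $s$.

In cases (a) and (c) let $y$ be linear coordinates centered at $\cK$ that diagonalize $\p u_0$, and put $y'=y$. In case (b) parametrize $\cK$ by a periodic map $\Upsilon$, using time as the parameter if $\cK$ is a streamline, and set
$$
x=\Upsilon(y_2)+y_1E_1(y_2)+y_3E_3(y_2),\qquad y'=(y_1,y_3).
$$
For a stagnation curve the $E_i$ are smooth unit eigenvector fields of $\p u_0$. For a streamline, $E_i(t)=e^{-\lambda_it}\p\f_t\,E_i(0)$, where the $E_i(0)$ are eigenvectors of the monodromy. These fields are periodic, possibly with twice the period of $\Upsilon$. In all cases $\cK=\{y'=0\}$, and in the new coordinates
$$
u_0=\iota e_2+\Lambda y+O(|y'|^2),
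$$
where $\iota=1$ for a streamline and $\iota=0$ otherwise.

We need a second system of coordinates $\zeta$ near $y=0$. If $\omega_0$ vanishes identically on $\cK$, let $\zeta=y$. If not, we are in case (b) and may assume $\omega_0\neq0$ at $y=0$. Then $\zeta$ labels the point reached from $y=(\zeta_1,0,\zeta_3)$ by following $\omega_0$ for time $\zeta_2$. In that case $\omega_0=\p_{\zeta_2}$, the $\zeta_2$-axis lies in $\cK$, and $\p y/\p\zeta$ has the form $\diag(1,*,1)$ at the origin.

Let $\chi\geq0$ be smooth, supported in $(-1,1)$, and equal to $1$ near $0$. Define
$$
\Theta=-\frac AN\sin(N\zeta_3)\prod_{i=1}^3\chi(\zeta_i/\tau),\qquad w(0)=\curl(\Theta\n\zeta_2),\qquad u(0)=u_0+\cB w(0).
$$
Then $\|w(0)\|_{C^j}\leq C_jAN^j$, so $\|u(0)-u_0\|_{C^\ell}\leq\delta$ for large $N$. With $J=\det(\p x/\p\zeta)$, near the $\zeta_2$-axis we have
\begin{equation}\label{e:data}
w(0)=AJ^{-1}\chi(\zeta_2/\tau)\cos(N\zeta_3)\,\p_{\zeta_1}.
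\end{equation}
Assume, aiming at a contradiction, that for arbitrarily large $N$ the solution exists on $[0,T_*]$ and satisfies there
\begin{equation}\label{e:contra}
d(u)\leq\e\ \text{ in cases (a), (b)},\qquad d(u)\leq|\log\delta|^{-3}\ \text{ in case (c)}.
\end{equation}

Pass to the frame of Lemma \ref{l:frame}. Proposition \ref{p:tame} with $q=k=2$ gives $\|V\|_{C^1}\leq CA^{1/2}e^{K_0t}$. Since also $\|V\|_{C^1}\leq1$, we may raise this bound to the power $c/K_0$:
\begin{equation}\label{e:low}
\|V(t)\|_{C^1}\leq CA^{2m}e^{ct}.
\end{equation}
Next, $\|V\|_{C^k}\leq C\|w\|_{W^{k-1,q}}^{1-3/q}\|w\|_{W^{k,q}}^{3/q}$. Proposition \ref{p:tame} and \eqref{e:choice1}--\eqref{e:choice2} therefore yield
\begin{equation}\label{e:high}
\|V(t)\|_{C^k}\leq CDN^{k-1}e^{(\lambda+(k-1)\nu+3\kappa)t}.
\end{equation}

\subsection{Trapped trajectories}
Write $u_0-\iota e_2-\Lambda y$ and $V$ in the coordinates $y$. Multiply both by a cutoff in $y'/\rho$ that equals $1$ for $|y'|\leq\rho$ and $0$ for $|y'|\geq2\rho$, and call the results $f$ and $g$. We obtain an equation on all of $\R^3$,
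\begin{equation}\label{e:ode}
\dot y=F(t,y)=\iota e_2+\Lambda y+f(y)+g(t,y),\qquad 0\leq t\leq T_*.
\end{equation}
In $\{|y'|\leq\rho\}$ its trajectories are fluid particles. All derivatives of $f$ are bounded, and $g$ obeys \eqref{e:low} and \eqref{e:high}. For small $\rho$ and $\e$ we have $|\p f|+|\p g|\leq\eta$.

We use the classical estimate of Perron. Let $\mu\notin\{\lambda_i\}$, and consider the equation $\dot z=(\Lambda+E(t))z+h$ on $[t_1,t_2]$, where $|E|\leq\eta$. Prescribe the components $z^-$ with $\lambda_i<\mu$ at $t_1$, and the remaining components $z^+$ at $t_2$. For small $\eta$ there is a unique solution, and
\begin{equation}\label{e:perron}
\sup e^{-\mu t}|z|\leq C\big(e^{-\mu t_1}|z^-(t_1)|+e^{-\mu t_2}|z^+(t_2)|+\sup e^{-\mu t}|h|\big).
\end{equation}
For $E=0$ this is immediate, and the general case follows by contraction. Both $C$ and the admissible $\eta$ depend only on a lower bound for $\min_i|\mu-\lambda_i|$. We call $\mu$ the weight. The same holds with $-\Lambda$ in place of $\Lambda$.

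Let $y^u$ denote the components with $\lambda_i>0$, and $y^{cs}$ the others. Call a solution $z$ of \eqref{e:ode} \emph{trapped} if $z^u(T_*)=0$. The same contraction, with weight $c$, shows that there is exactly one trapped trajectory for each value of $z^{cs}(0)$. We record three properties.

First, let $\bar y\in\cK$, and let $x(t)$ be the trapped trajectory with $x^{cs}(0)=\bar y^{cs}$. Then \eqref{e:perron} and \eqref{e:low} give
\begin{equation}\label{e:base}
|x(t)-\bar y-\iota te_2|\leq CA^{2m}e^{ct}.
\end{equation}

Second, comparison with the case $E=0$ shows that any two trapped trajectories satisfy
\begin{equation}\label{e:graph}
|z^u(0)-\tilde z^u(0)|\leq C\eta\,|z^{cs}(0)-\tilde z^{cs}(0)|.
\end{equation}

Third, a trapped trajectory that starts within $C/N$ of $\cK$ is a fluid particle, because
\begin{equation}\label{e:stay}
|z'(t)|\leq\rho/2,\qquad 0\leq t\leq T_*.
\end{equation}
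In cases (a) and (b), $\Lambda$ is hyperbolic on $y'$, and Duhamel's formula gives $|z'|\leq C/N+C(\rho^2+\e)$. In case (c), \eqref{e:contra} gives $|f|+|g|\leq CT_*^{-3}$ for $|y|\leq T_*^{-3/2}$. The contraction then maps the set $\{\sup|z|\leq T_*^{-3/2}\}$ into its subset $\{\sup|z|\leq C/N+CT_*^{-2}\}$. This is the only place where the stronger assumption in \eqref{e:contra} is used.

\subsection{Polynomial curves close to the trapped set}
Put $\alpha=\lambda+4\kappa$ and define $T$ by $De^{\alpha T}=1$. Then $1\leq T\leq|\log A|/(2c)=T_*/4$. The point of the next lemma is that its error $D/N=AN^{-1/2}$ is smaller than the amplitude $A$ of the ripple \eqref{e:data}.

\begin{lemma}\label{l:curve}
Let $x(t)$ be a trapped trajectory with $x(0)$ in a fixed bounded set. There are polynomials $p,n:\R\to\R^3$ of degree at most $s$, with coefficients bounded independently of $N$, such that
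$$
p(0)=x(0),\qquad |\p_\sigma p(0)-e_3|+|n(0)-e_1|\leq1/10.
$$
Moreover, for each $|\sigma|\leq10(s+1)/N$ there is a trapped trajectory $z_\sigma$ with
\begin{equation}\label{e:contact}
|z_\sigma(0)-p(\sigma)|\leq CD/N,\qquad |z_\sigma(t)-x(t)|\leq CN^{-1}e^{-ct}\quad\text{for }t\leq T,
\end{equation}
and every solution of $\dot\Omega=\p F(t,z_\sigma)\Omega$ satisfies
\begin{equation}\label{e:normal}
|n(\sigma)\cdot\Omega(0)|\leq CD\max_{0\leq t\leq T}e^{6\kappa t}|\Omega(t)|.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: weights.} Let $\gamma=\alpha/(k-1)$. Choose $\kappa_1\in(0,\kappa/k)$ so that, with $\nu'=\nu-\kappa_1$ and $\lambda'=\lambda-\kappa_1$, no $\lambda_i$ lies in $-\nu'+\gamma\Z$ or in $\lambda'+\gamma\Z$. These progressions are then at a positive distance from the $\lambda_i$. Apart from $c$ and $\kappa$, the only weights we use lie in $-\nu'+\gamma\Z$ for $\Lambda$, and in $-\lambda'+\gamma\Z$ for $-\Lambda$. So one value of $\eta$ serves for all $s$. Note that $\nu'\geq\max(\gamma,c)$.

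On $[0,T]$ put
$$
\theta(t)=e^{-\gamma t}+ND^{1/(k-1)}e^{\gamma t},\qquad \cL(t)=e^{\nu't}\theta(t)\geq1.
$$
Since $De^{\alpha t}\leq1$, $s\geq k$ and $N^{-s}\leq D$, we have
\begin{equation}\label{e:theta}
\theta/N\leq2,\qquad (\theta/N)^s\leq CDe^{\alpha t}.
\end{equation}
By \eqref{e:high},
\begin{equation}\label{e:gk}
\|\n^kg\|_\infty\leq CDe^{\alpha t}(Ne^{\nu't})^{k-1}\leq C\cL^{k-1}.
\end{equation}
Interpolation with $|\p g|\leq1$ gives $\|\n^jg\|_\infty\leq C\cL^{j-1}$ for $1\leq j\leq k$.

Let $\tilde F$ be obtained from $F$ by replacing $g$ with its Taylor polynomial of degree $k-1$ at $x(t)$. Within distance $C/\cL$ of $x(t)$ we then have
\begin{equation}\label{e:Ft}
|\n^j\tilde F|\leq C_j\cL^{j-1}\qquad\text{for all }j\geq1.
\end{equation}

\emph{Step 2: a moving polynomial curve.} We look for $P=x(t)+\sum_{j=1}^sp_j(t)\sigma^j$ such that $\p_tP-\tilde F(t,P)=O(\sigma^{s+1})$ and
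\begin{equation}\label{e:jets}
|p_j(t)|\leq Ce^{-\nu't}\theta^{j-1}.
\end{equation}
Matching powers of $\sigma$ gives $\dot p_j=\p F(t,x)p_j+h_j$. Here $h_1=0$, and $h_j$ is a linear combination of terms $\n^i\tilde F(t,x)(p_{j_1},\dots,p_{j_i})$ with $i\geq2$ and $j_1+\dots+j_i=j$.

For $p_1$ use the weight $-\nu'$, with data $e_3$ at $t=0$ and zero at $t=T$. Comparison with $e^{-\nu t}e_3$ gives $|p_1(0)-e_3|\leq C\eta$. For $j\geq2$, induction and \eqref{e:Ft} give $|h_j|\leq Ce^{-\nu't}\theta^{j-1}$. This bound is comparable to a sum of two exponentials, with rates $-\nu'\pm(j-1)\gamma$. Split $h_j$ accordingly and apply \eqref{e:perron} to each part, with zero data. This proves \eqref{e:jets}.

For $\sigma$ in the stated range, $|P-x|\leq Ce^{-\nu't}/N\leq C/\cL$, and $|\p_\sigma^jP|\leq Ce^{-\nu't}\theta^{j-1}$ for $j\geq1$. By the chain rule and \eqref{e:Ft},
\begin{equation}\label{e:comp}
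|\p_\sigma^{j+1}\tilde F(t,P)|\leq Ce^{-\nu't}\theta^{j},\qquad |\p_\sigma^j[\p\tilde F(t,P)]|\leq C\theta^j,\qquad j\geq0.
\end{equation}
We estimate the Taylor remainder in $\sigma$ by \eqref{e:comp} and \eqref{e:theta}, and the difference $F-\tilde F$ by \eqref{e:gk}. With $\mu=\alpha-\nu'$ the result is
\begin{equation}\label{e:defect}
|\p_tP-F(t,P)|\leq C\frac DNe^{\mu t},\qquad |\p F(t,P)-\p\tilde F(t,P)|\leq CDe^{\alpha t}.
\end{equation}

\emph{Step 3: shadowing.} We have $\mu=-\lambda_2+4\kappa+\kappa_1$. If $\lambda_2\leq0$ then $0<\mu<\lambda_1$, and if $\lambda_2>0$ then $\lambda_3<\mu<\lambda_2$. So the weight $\mu$ separates $y^{cs}$ from $y^u$.

Let $\psi(t)$ be a cutoff with bounded derivative, equal to $1$ for $t\leq T-1$ and to $0$ for $t\geq T$. Put $\hat P=x+\psi\,(P-x)$ on $[0,T_*]$. On $[T-1,T]$ we have $|P-x|\leq CDN^{-1}e^{\mu t}$. Hence $\hat P$ obeys the first bound in \eqref{e:defect} on $[0,T_*]$, and $\hat P^u(T_*)=0$.

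Let $p(\sigma)=P(0,\sigma)$, and let $z_\sigma$ be the trapped trajectory with $z_\sigma^{cs}(0)=p^{cs}(\sigma)$. Applying \eqref{e:perron} to $z_\sigma-\hat P$, we get
\begin{equation}\label{e:shadow}
|z_\sigma-P|\leq C\frac DNe^{\mu t}\leq\frac CNe^{-\nu't},\qquad 0\leq t\leq T.
\end{equation}
This proves \eqref{e:contact}.

\emph{Step 4: a moving normal.} In the same way we construct $H=\sum_{j=0}^{s-1}n_j(t)\sigma^j$ with
$$
\p_tH+\p\tilde F(t,P)^\top H=O(\sigma^s),\qquad |n_j|\leq Ce^{-\lambda't}\theta^j.
$$
For $n_0$ use the weight $-\lambda'$ and the data $e_1$ at $t=0$, so that $|n_0(0)-e_1|\leq C\eta$. For $j\geq1$ the source is at most $Ce^{-\lambda't}\theta^j$ by \eqref{e:comp}, and we use the weights $-\lambda'\pm j\gamma$. The Taylor remainder is at most $Ce^{-\lambda't}(\theta/N)^s$. Also, by \eqref{e:shadow},
$$
|\p F(t,z_\sigma)-\p F(t,P)|\leq C\cL\,|z_\sigma-P|\leq CDe^{\alpha t}.
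$$
Combining these bounds with \eqref{e:theta}, \eqref{e:defect} and $\alpha-\lambda'\leq5\kappa$, we obtain
$$
|\p_tH+\p F(t,z_\sigma)^\top H|\leq CDe^{5\kappa t},\qquad |H(T,\sigma)|\leq Ce^{-\lambda'T}\leq CDe^{5\kappa T}.
$$
Integrating $\frac d{dt}(H\cdot\Omega)$ over $[0,T]$ gives \eqref{e:normal} with $n(\sigma)=H(0,\sigma)$.
\end{proof}

\section{Vortex lines in the trapped set}\label{s:end}

Let $I=[0,\pi(s+1)/N]$. We will deduce from \eqref{e:contra} a relation
\begin{equation}\label{e:absurd}
\Psi(\varsigma)+\varpi A\cos N\varsigma=o(A)\qquad\text{uniformly for }\varsigma\in I.
\end{equation}
Here each derivative of $\Psi$ will be bounded on $I$ independently of $N$, and the number $\varpi$ will be bounded away from zero. Such a relation is impossible. Indeed, take the finite difference of order $s+1$ with step $\pi/N$. For $\Psi$ it is $O(N^{-s-1})=o(A)$, while for the second term it has modulus $2^{s+1}|\varpi|A$.

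We apply Lemma \ref{l:curve} to trajectories $x(t)$ as in \eqref{e:base}, with $\bar y$ on the $\zeta_2$-axis and $|\zeta_2|\leq2\tau$. Then $|x(0)-\bar y|\leq CA^{2m}=o(1/N)$, so \eqref{e:stay} applies to every $z_\sigma$. For small $\tau$ we have $d\zeta_3/d\sigma\geq1/2$ along $p$ in the range of the lemma. Hence we can use $\varsigma=\zeta_3(p(\sigma))$ as a parameter. It covers $I$, and the inverse function $\sigma(\varsigma)$ has derivatives bounded independently of $N$.

\subsection{The vorticity does not vanish identically on $\cK$}
Here $y^u=y_1$. Let $W$ be the set of initial points of trapped trajectories. For small $\tau$, \eqref{e:graph} shows that any two points of $W$ in the cube $|\zeta_i|\leq3\tau$ satisfy
\begin{equation}\label{e:cone}
|\Delta\zeta_1|\leq C(|\Delta\zeta_2|+|\Delta\zeta_3|).
\end{equation}

Let $z$ be a trapped trajectory that obeys \eqref{e:stay}. We claim that a point reached from $z(0)$ by following $\omega(0)$ for a time at most $5\tau$ lies within $CA^2$ of $W$. Indeed, the fluid carries integral curves of $\omega(0)$ to integral curves of $\omega(t)$ and preserves their parametrization. Since $\omega$ is bounded, the particle $\tilde z$ that starts at this point stays within $C\tau\leq\rho/4$ of $z$. So $\tilde z$ solves \eqref{e:ode}, and $|\tilde z^u(T_*)|\leq\rho$. Compare it with the trapped trajectory that has the same $y^{cs}$ at $t=0$. By \eqref{e:perron} with weight $c$, their initial points differ by at most $Ce^{-cT_*}=CA^2$.

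Apply Lemma \ref{l:curve} at the two points of $\cK$ with $\zeta_2=\pm2\tau$, which lie on opposite sides of the support of $w(0)$. We obtain two curves
$$
\zeta=(X_\pm(\varsigma),Y_\pm(\varsigma),\varsigma),\qquad\varsigma\in I,
$$
with bounded derivatives. Both lie within $o(A)$ of $W$, and $Y_\pm=\pm2\tau+o(1)$.

Start from the point $z_\sigma(0)\in W$ that lies within $o(A)$ of $(X_-,Y_-,\varsigma)$. Follow $\omega(0)=\p_{\zeta_2}+w(0)$ until $\zeta_2=Y_+$. By \eqref{e:data} we arrive within $o(A)$ of
$$
(X_-+\varpi A\cos N\varsigma,\ Y_+,\ \varsigma),\qquad \varpi=\int J^{-1}(0,\zeta_2,0)\chi(\zeta_2/\tau)\,d\zeta_2\neq0.
$$
By the claim this point is within $o(A)$ of $W$. So is the point $(X_+,Y_+,\varsigma)$. Now \eqref{e:cone} gives \eqref{e:absurd} with $\Psi=X_--X_+$.

\subsection{The vorticity vanishes identically on $\cK$}
Apply Lemma \ref{l:curve} with $\bar y=0$. The vector $\Omega(t)=\omega(t,z_\sigma(t))$, written in the coordinates $y$, solves $\dot\Omega=\p F(t,z_\sigma)\Omega$ and is bounded on $[0,T_*]$. Since $|\omega_0|\leq C|y'|$, the estimates \eqref{e:low}, \eqref{e:base} and \eqref{e:contact} give
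$$
|\Omega(t)|\leq C(N^{-1}e^{-ct}+A^{2m}e^{ct}),\qquad t\leq T.
$$
We use this bound up to the time $t_0=m|\log A|/c$, before which its second term is at most $CA^m$.

If $t_0<T$, then $|\Omega(t_0)|\leq CA^m$. On $[t_0,T_*]$ write $\Omega$ as the sum of two solutions. The first carries the data $\Omega^{cs}(t_0)$, and the second carries the data $\Omega^u(T_*)$. By \eqref{e:perron} with weights $\kappa$ and $c$, they are bounded by $CA^me^{\kappa t}$ and $Ce^{-c(T_*-t)}$ respectively. The latter is at most $CA$ for $t\leq T$. Altogether,
$$
|\Omega(t)|\leq C(N^{-1}e^{-ct}+A^me^{\kappa t}),\qquad t\leq T.
$$
Our choices give $6\kappa\leq c$, $e^{7\kappa T}\leq A^{-m/2}$ and $A^{m/2}\leq1/N$. So \eqref{e:normal} yields
$$
|n(\sigma)\cdot\Omega(0)|\leq CD/N=o(A).
$$

The field $\omega(0)$ is Lipschitz uniformly in $N$. By \eqref{e:contact} we may therefore replace $\Omega(0)$ with $\omega(0,p(\sigma))$. In view of \eqref{e:data}, this is \eqref{e:absurd} with
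$$
\Psi=n(\sigma)\cdot\omega_0(p(\sigma)),\qquad \varpi=J(0)^{-1}\,n(0)\cdot e_1.
$$

Thus \eqref{e:contra} fails for all large $N$. When $\nu_*>0$ this proves (ii), with $C_0=4/c$ and $\e_0=\e$ in cases (a) and (b), and with $|\log\delta|^{-3}$ in place of $\e_0$ in case (c). Together with Section \ref{s:zero}, this completes the proof of Theorem \ref{t:main}. \qed

\begin{remark}
The vorticity itself is amplified almost to order one. Let $\ell\geq3$, and let $t_\delta$ be the first time at which $d(u)=\e_0$. Up to that time $\n u$ is bounded, so $\|u\|_{H^3}\leq\delta^{-C}$. For $v=u-u_0$ and $w=\curl v$, the logarithmic inequality
\begin{equation}\label{e:log}
\|v\|_{C^1}\leq C\|w\|_\infty\log\big(e+\|v\|_{H^3}/\|w\|_\infty\big)
\end{equation}
then gives $\|w(t_\delta)\|_\infty\geq C^{-1}|\log\delta|^{-1}$.
\end{remark}

\begin{remark}
The third dimension is essential. The flow $u_0=\n^\perp(\sin x_1+\sin x_2)$ on $\T^2$ has saddles, so its planar linearization grows exponentially in $\sol$ \cite{FV}. Take a planar perturbation of mean zero and of size $\delta$ in $C^3$. Conservation of $\|\omega\|_2^2-\|u\|_2^2$ keeps the vorticity outside the first Fourier shell of size $O(\delta)$ in $L^2$. Every field in that shell is steady, so $\|w\|_2\leq C\delta(1+t)$.

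While $\|v\|_{C^1}\leq1$, it follows that $\|v\|_\infty\leq C\|w\|_4\leq C\delta^{1/2}(1+t)^{1/2}$. The equation $w_t+u\cdot\n w=-v\cdot\n\omega_0$ then gives $\|w\|_\infty\leq C\delta^{1/2}(1+t)^{3/2}$. By \eqref{e:log}, for any $C_0$ and small $\delta$ we get $\|v\|_{C^1}\leq\delta^{1/3}$ up to time $C_0|\log\delta|$. So in the plane (i) holds and (ii) fails.
\end{remark}

\begin{remark}
Three questions remain. The first is whether the logarithmic loss at exceptional points can be removed. It arises only when such a point realizes $(\lambda_*,\nu_*)$, because a small perturbation may then sweep all particles past it. The second is whether $\Gamma>0$ forces a deviation of order one in $L^2$. Our method stops when the gradient of the perturbation ceases to be small, and at that moment its energy may still be tiny. The third is whether non-constant flows with $\Gamma=0$ are always unstable from $C^\infty$ to $C^1$ on longer time scales.
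\end{remark}

\end{document}
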